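\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[a4paper, twoside=false, vmargin={2cm,3cm}, includehead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathsf A}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
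\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\nn}[1]{\lvert\!|\!| #1|\!|\!\rvert}

\begin{document}

\title{Multiple correlation sequences along sparse sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A multiple correlation sequence of commuting transformations is known to differ from a uniform limit of nilsequences by a null sequence. We prove that this error term remains null along every non-constant integer polynomial, along $\lfloor n^c\rfloor$ and more general Hardy field sequences, and along the values of these sequences at the primes. We derive this from a formula for the $L^2$-limit of multiple ergodic averages in which all transformations have the same sparse iterate. This settles conjectures of N.~Frantzikinakis and of N.~Frantzikinakis and B.~Kuca, who obtained the formula for two transformations and weak limits. It also gives the multidimensional Szemer\'edi theorem with common difference $\lfloor n^c\rfloor$ or a value of an intersective polynomial. The main new step is a degree lowering argument for the projection of the whole product onto a factor generated by families of nilsequences.
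\end{abstract}

\subjclass[2020]{Primary: 37A30; Secondary: 05D10, 11B30, 37A44.}
\keywords{Correlation sequences, nilsequences, Hardy fields, box seminorms.}

\maketitle

\section{Introduction and results}

\subsection{Main result}
We call $(X,\cX,\mu,T_1,\ldots,T_\ell)$ a \emph{system} if $T_1,\ldots,T_\ell$ are commuting automorphisms of the standard probability space $(X,\cX,\mu)$. Functions $f_1,\ldots,f_\ell\in L^\infty(\mu)$ define the \emph{correlation sequence of length $\ell$}
\begin{equation}\label{E:a}
a(n):=\int T_1^nf_1\cdots T_\ell^nf_\ell\,d\mu,\qquad n\in\Z.
\end{equation}
The aim of the structure theory of these sequences is to describe them in terms of the following two classes.

\begin{definition}
Let $\Gamma$ be a discrete cocompact subgroup of an $s$-step nilpotent Lie group $G$. For $g\in G$ and $\Phi\in C(G/\Gamma)$ we call $(\Phi(g^n\Gamma))_{n\in\Z}$ an \emph{$s$-step nilsequence}; for $s=0$ we mean a constant. A bounded sequence $(e(n))$ is \emph{null} if $\lim_{N-M\to\infty}\frac1{N-M}\sum_{n=M}^{N-1}|e(n)|^2=0$.
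\end{definition}

For powers of one transformation, V.~Bergelson, B.~Host, and B.~Kra \cite{BHK05} in the ergodic case, and A.~Leibman \cite{L15} in general, showed that \eqref{E:a} is a uniform limit of nilsequences plus a null sequence. The first result for arbitrary systems is due to N.~Frantzikinakis.

\begin{theorem*}[{\cite[Theorem 1.1]{Fr15}}]
For every correlation sequence $a$ of length $\ell$ and every $\varepsilon>0$, some $(\ell-1)$-step nilsequence $\psi$ satisfies
$$
\lim_{N-M\to\infty}\frac1{N-M}\sum_{n=M}^{N-1}|a(n)-\psi(n)|^2\le\varepsilon .
$$
\end{theorem*}

J.~Leng \cite{Leng} obtained a decomposition with a null error term, and J.~Andreevski and F.~Hern\'andez \cite{AH26} recently did so for polynomial iterates and nilpotent actions. A null sequence, however, can be arbitrary on a set such as the squares. So these decompositions do not say whether the structured part of $a$ also describes $a(n^2)$ or $a(\lfloor n^{3/2}\rfloor)$. We prove that it does.

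\begin{definition}
A sequence $r\colon\N\to\Z$ is \emph{admissible} if it is of one of two types:
\begin{enumerate}
\item[(P)] $r\in\Z[t]$ is a non-constant polynomial;
\item[(H)] $r(n)=\lfloor u(n)\rfloor$, where $u$ belongs to a Hardy field, has polynomial growth, and $|u(t)-cp(t)|/\log t\to\infty$ for all $c\in\R$ and $p\in\Z[t]$.
\end{enumerate}
\end{definition}
In (H) one can take $u(t)=t^c$ with $c>0$ not an integer, $t\log t$, or $\sqrt2\,t^2+t$. We write $p_n$ for the $n$-th prime.

\begin{theorem}\label{T:1}
Let $\ell\in\N$ and let $a$ be given by \eqref{E:a}, with $\norm{f_i}_\infty\le1$ for all $i$. Then $a=a_{st}+a_{er}$, where
\begin{enumerate}[(i)]
\item $a_{st}$ is a uniform limit of $(\ell-1)$-step nilsequences and is bounded by $1$;
\item $a_{er}$ is null;
\item for every admissible sequence $r$,
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N|a_{er}(r(n))|^2=\lim_{N\to\infty}\frac1N\sum_{n=1}^N|a_{er}(r(p_n))|^2=0 .
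$$
\end{enumerate}
\end{theorem}

\begin{remarks}
The new assertion is (iii). It proves a conjecture of N.~Frantzikinakis and B.~Kuca \cite[Conjecture 3]{FK25b}, who established the case $\ell=3$ in our indexing \cite[Theorem 1.6]{FK25b}. Earlier, A.~Le \cite{Le20} treated powers of one transformation. For general systems, the sequence $(p_n)$ itself was handled with an $\varepsilon$ error in \cite{LMR21} and exactly in \cite{Leng}. For polynomial $r$, the theorem of \cite{AH26} gives $(a(r(n)))$ a structured part of its own but does not identify it. By (iii), it is $(a_{st}(r(n)))$.

Some hypothesis on $r$ is necessary, since (iii) fails along rigid sequences \cite{Le20}.
\end{remarks}

\subsection{A more general result}
Theorem~\ref{T:1} follows from a limit formula. Fix an admissible $r$, and let $d_W(c)$ be the density of the set of $n\in\N$ with $r(n)\equiv c \pmod W$. For a bounded sequence $v$ of numbers, or of elements of $L^2(\mu)$, we put
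$$
\A_Wv:=\sum_{c=1}^{W}d_W(c)\lim_{N\to\infty}\frac1N\sum_{m=1}^Nv(Wm+c),\qquad \A v:=\lim_{w\to\infty}\A_{w!}v,
$$
when the limits exist. The limit in $w$ is taken in the weak topology.

\begin{theorem}\label{T:2}
Let $r$ be admissible, let $(X,\cX,\mu,T_1,\ldots,T_\ell)$ be a system, and for $f_1,\ldots,f_\ell\in L^\infty(\mu)$ put $v(m):=T_1^mf_1\cdots T_\ell^mf_\ell$. Then $\A v$ exists and
\begin{equation}\label{E:main}
\lim_{N\to\infty}\frac1N\sum_{n=1}^NT_1^{r(n)}f_1\cdots T_\ell^{r(n)}f_\ell=\A v\quad\text{in }L^2(\mu).
\end{equation}
If $r$ is of type (H), the right side equals $\lim_{N\to\infty}\frac1N\sum_{n=1}^NT_1^nf_1\cdots T_\ell^nf_\ell$.
\end{theorem}

For $r(n)=\lfloor n^c\rfloor$ this solves \cite[Problem 29]{Fr16}, restated as \cite[Conjecture 1]{FK25b}. For $\ell=2$ and weak limits the formula is proved in \cite{FK25b}, where longer averages and mean convergence are left open; see also \cite{Da25} for $\ell=2$ and $1<c<23/22$. For type (P) the limit exists by a theorem of M.~Walsh \cite{W12}, and our contribution is its value.

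The proof is by induction on the number of functions $f_i$ that are not measurable with respect to a Host--Kra factor of $T_i$. Let $J$ be the set of their indices. The other functions act as nilsequence weights that depend on the point. In the joining defined by the averages \eqref{E:main} these weights generate a factor $\cN$, and we study the conditional expectation $G$ of $\bigotimes_{i\in J}f_i$ on $\cN$. For any $j\in J$, the induction hypothesis lets us assume that a certain box seminorm of $f_j$ vanishes. We use this to show that the box seminorms of $G$ built from the $T_j$ with $j\in J$ vanish, adding one transformation at a time. A separate argument shows that $G$ must then be zero. The only structure theory needed is for box seminorms in which a single transformation is repeated.

Several ingredients come from earlier work. The Cauchy--Schwarz step in Proposition~\ref{P:lower} is modelled on the degree lowering method of S.~Peluse \cite{P19}. Passing control from one function to another is the idea behind the seminorm smoothing of \cite{FK25a,FK25b}. Lemma~\ref{L:ext} is a variant of the extensions of T.~Austin \cite{Au10} and B.~Host \cite{H09}; related ones appear in \cite{Leng,FK25b}. For Taylor expansion of Hardy sequences and for suspension flows in this context, see \cite{FW09} and \cite{Ko18}.

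\subsection{Applications}
A polynomial in $\Z[t]$ is \emph{intersective} if it has a root modulo every positive integer.

\begin{theorem}\label{T:3}
Let $r$ be of type (H), or a non-constant intersective polynomial. Then for every system and every set $A$ with $\mu(A)>0$,
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\mu\big(A\cap T_1^{-r(n)}A\cap\cdots\cap T_\ell^{-r(n)}A\big)>0 .
$$
\end{theorem}

By Furstenberg's correspondence principle, for all $v_1,\ldots,v_\ell\in\Z^d$, every subset of $\Z^d$ of positive upper Banach density therefore contains a pattern $x,x+r(n)v_1,\ldots,x+r(n)v_\ell$ with $r(n)\neq0$. The polynomial statement is the case of equal polynomials in a conjecture of V.~Bergelson, A.~Leibman, and E.~Lesigne \cite{BLL08}. It was known when $r(0)=0$ \cite{BL96}, for powers of one transformation \cite{BLL08}, and for $\ell=2$ \cite{FK25b}. The opposite case of pairwise independent polynomials is treated in \cite{FS26}.

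In \cite{Fr15} the next criterion is proved for sequences $(r_n)$ of linear growth, and it is conjectured that no growth condition is needed. We obtain it for a large class of sparse sequences.

\begin{theorem}\label{T:4}
Let $r$ be admissible and let $k_1<k_2<\cdots$ be positive integers with $k_n=O(n)$. Let $(r_n)$ be one of the sequences $(r(k_n))$, $(r(p_{k_n}))$. For $\ell\in\N$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\frac1N\sum_{n=1}^N\psi(r_n)$ converges for all $(\ell-1)$-step nilsequences $\psi$;
\item $\frac1N\sum_{n=1}^Na(r_n)$ converges for all correlation sequences $a$ of length $\ell$.
\end{enumerate}
\end{theorem}

\subsection{A conjecture}
Our argument uses that the iterates in \eqref{E:a} are linear, and it does not prove the following.

\begin{conjecture}
The null part of a correlation sequence with arbitrary polynomial iterates, as provided by \cite{AH26}, has property (iii) of Theorem~\ref{T:1}.
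\end{conjecture}

\subsection{Notation}
We put $[N]:=\{1,\ldots,N\}$ and $Tf:=f\circ T$. The average over a finite set $A$ is $\E_{n\in A}$, complex conjugation is $\cC$, and the $\sigma$-algebra of $T$-invariant sets is $\cI(T)$. In a list of transformations, $T^{\times s}$ stands for $s$ copies of $T$. For $\xi\in\R$, $\{\xi\}$ is the fractional part and $\norm{\xi}$ the distance to $\Z$. Passing to a topological model, we assume that $X$ is compact and metric and that the $T_i$ are homeomorphisms.

\section{Proofs of results}

\subsection{Box seminorms}
Let $(U^v)_{v\in\Z^d}$ be a measure preserving action, $P_j\colon\Z^t\to\Z^d$ polynomials, and $g_j$ bounded functions. \emph{Walsh's theorem} \cite{W12,Z16} states that the averages of $\prod_jU^{P_j(h)}g_j$ over any F{\o}lner sequence in $\Z^t$ converge in $L^2$, to a limit that does not depend on the sequence. Hence the limit can also be computed by averaging over the variables successively, in any order \cite[Lemma 1.1]{BL15}. We call this the \emph{Fubini principle}.

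Let $L=(R_1,\ldots,R_t)$ be a non-empty list of commuting automorphisms of $(X,\cX,\mu)$. For bounded functions $f_\omega$, $\omega\in\{0,1\}^t\setminus\{0\}$, the $L^2$-limit
$$
\cD_L(f_\omega):=\lim_{H\to\infty}\E_{h\in[H]^t}\prod_{\omega\ne0}\cC^{|\omega|}R_1^{\omega_1h_1}\cdots R_t^{\omega_th_t}f_\omega
$$
is called a \emph{dual function}. We write $\cD_Lf$ when every $f_\omega$ equals $f$, and define $\nn f_L^{2^t}:=\int f\,\cD_Lf\,d\mu$. The following facts are standard; see \cite{HK05,H09,TZ16}.
\begin{enumerate}
\item[(B1)] $\nn\cdot_L$ is a seminorm, bounded by the $L^{2^t}$-norm. It does not depend on the order of the entries of $L$ and does not decrease when entries are added. Also $|\int f_0\,\cD_L(f_\omega)\,d\mu|\le\prod_{\omega\in\{0,1\}^t}\nn{f_\omega}_L$.
\item[(B2)] There is a $\sigma$-algebra $\cZ_L$ such that $\nn f_L=0$ if and only if $\E(f|\cZ_L)=0$. The dual functions span a dense subspace of $L^1(\cZ_L)$. Automorphisms commuting with $L$ preserve $\cZ_L$. We have $\cZ_{(R)}=\cI(R)$, and eigenfunctions of $R$ are $\cZ_{(R,R)}$-measurable.
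\item[(B3)] If $f$ is measurable with respect to a factor, then $\E(f|\cZ_L)$ is the same whether it is computed in the factor or in the whole system.
\end{enumerate}
For the empty list we let $\cD_Lf:=1$ and take $\cZ_L$ to be trivial. For lists of any length $t\ge0$ the Fubini principle gives
\begin{equation}\label{E:ind}
\nn f_{L,R}^{2^{t+1}}=\lim_{H\to\infty}\E_{h\in[H]}\int f\cdot R^h\bar f\cdot\cD_L(f\cdot R^h\bar f)\,d\mu .
\end{equation}

We need the following case of a result of S.~Donoso, A.~Ferr\'e Moragues, A.~Koutsogiannis, and W.~Sun.

\begin{theorem}[{\cite[Theorem 2.5]{DFKS24}}]\label{T:PET}
Let $(U^v)_{v\in\Z^d}$ be a measure preserving action and $P_1,\ldots,P_q\colon\Z^t\to\Z^d$ non-constant polynomials. Suppose that for each $j$ the coefficients of top degree of $P_j$ are multiples of a standard basis vector $v_j$. If $g_0,\ldots,g_q$ are bounded and $\nn{g_0}_L=0$ for every list $L$ with entries in $\{U^{v_1},\ldots,U^{v_q}\}$, then
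$$
\lim_{H\to\infty}\E_{h\in[H]^t}\int g_0\cdot U^{P_1(h)}g_1\cdots U^{P_q(h)}g_q\,d\mu=0 .
$$
\end{theorem}

To obtain this form, merge the polynomials that differ by a constant and compose the integrand with $U^{-P_1(h)}$. The groups that \cite{DFKS24} then attaches to $g_0$ are the groups $\Z v_j$.

Given a system and a set $J\subset[\ell]$, we put for $j\in J$ and $s\in\N$
$$
L(j,s):=\big(T_j^{\times s},\,(T_jT_i^{-1})_{i\in J\setminus\{j\}}\big).
$$

\begin{lemma}\label{L:ext}
Fix $J$, $j$, and $s$. Every system has an extension in which $\cZ_{L(j,s)}$ is contained in
$$
\cW:=\cZ_{T_j^{\times s}}\vee\bigvee_{i\in J\setminus\{j\}}\cI(T_jT_i^{-1}).
$$
\end{lemma}

\begin{proof}
Let $R_1,\ldots,R_t$ be the transformations $T_jT_i^{-1}$, $i\in J\setminus\{j\}$; we may assume $t\ge1$. Together with $T_j$ and the $T_i$, $i\notin J$, they correspond to a basis of $\Z^\ell$. Define a measure on $X^*:=X^{\{0,1\}^t}$ by
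$$
\int\bigotimes_\omega f_\omega\,d\mu^*:=\lim_{H\to\infty}\E_{h\in[H]^t}\int\prod_\omega R_1^{\omega_1h_1}\cdots R_t^{\omega_th_t}f_\omega\,d\mu .
$$
Let $R_i$ act on $X^*$ by moving only the coordinates with $\omega_i=0$, and let the other basis elements act diagonally. These maps commute and preserve $\mu^*$, and the coordinate $\omega=0$ is a factor map onto $X$. Each of the other coordinates is fixed by some $R_i$, so it is $\cW(X^*)$-measurable. For $|f|\le1$ and $F:=\bigotimes_\omega\cC^{|\omega|}f$, the Fubini principle, (B2), and (B1) now give
\begin{equation}\label{E:ext}
\nn f_{L(j,s)}^{2^t}=\nn F_{T_j^{\times s}}=\nn{\E(F|\cW(X^*))}_{T_j^{\times s}}\le\norm{\E(f|\cW(X^*))}_{L^{2^s}} .
\end{equation}
Let $X_1:=X$ and $X_{n+1}:=X_n^*$, and let $X_\infty$ be the inverse limit. Suppose that $|f|\le1$ on $X_\infty$ and $\E(f|\cW(X_\infty))=0$. Apply \eqref{E:ext} to $\E(f|X_n)$, use that $\cW(X_{n+1})\subset\cW(X_\infty)$, and let $n\to\infty$. We get $\nn f_{L(j,s)}=0$. By (B2), $X_\infty$ has the required property.
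\end{proof}

\begin{lemma}\label{L:lin}
Let $S$ be an automorphism that commutes with $T_1,\ldots,T_\ell$. Let $b_i$, $i\in J$, be bounded functions with $Sb_i=T_ib_i$, and let $F$ be bounded and $\cZ_{S^{\times s}}$-measurable. If $\nn{b_j}_{L(j,s)}=0$ for some $j\in J$, then $\int F\prod_{i\in J}b_i\,d\mu=0$.
\end{lemma}

\begin{proof}
Let $L:=(S^{\times s},(ST_i^{-1})_{i\in J\setminus\{j\}})$. Then $F\prod_{i\ne j}b_i$ is $\cZ_L$-measurable. Since $S$ and $T_j$ agree on all translates of $b_j$, we have $\nn{b_j}_L=\nn{b_j}_{L(j,s)}=0$. Now apply (B2).
\end{proof}

\subsection{Nilsequences}
We use four known results.
\begin{enumerate}
\item[(N1)] Every $(\ell-1)$-step nilsequence is a uniform limit of correlation sequences of length $\ell$ \cite[Proposition 2.4]{Fr15}. The proof there works for all $n\in\Z$.
\item[(N2)] If $s\ge2$ and $f$ is $\cZ_{T^{\times s}}$-measurable with $|f|\le1$, then $f$ is an $L^1$-limit of functions $f'$ such that $|f'|\le1$ and $(f'(T^mx))_m$ is an $(s-1)$-step nilsequence for almost every $x$ \cite[Proposition 3.1]{CFH11}. This rests on the structure theorem of \cite{HK05}.
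\item[(N3)] Let $\psi$ be a nilsequence. If $r$ is of type (H), then $(\psi(r(n)))$ and $(\psi(n))$ have the same Ces\`aro limit \cite[Theorem 1.2]{Fr09}. The same is true for $r$ of type (P) if $\psi$ comes from a totally ergodic nilsystem \cite[Section 2]{Fr08}.
\item[(N4)] Let $\Phi$ be a continuous function on a filtered nilmanifold $G/\Gamma$ of degree less than $t$. For each $\varepsilon>0$ there is $C$ such that
$$
|\E_{h\in[H]}c(h)\Phi(g(h)\Gamma)|\le\varepsilon+C\norm c_{U^t[H]}^{2^t}
$$
for all $H$, all $c$ bounded by $1$, and all polynomial sequences $g$ adapted to the filtration \cite[Appendix G]{GTZ11}.
\end{enumerate}
Here $\norm c_{U^t[H]}^{2^t}$ is the average of $\prod_{\omega\in\{0,1\}^t}\cC^{|\omega|}c(m+\omega\cdot h)$ over those $(m,h)\in\Z^{1+t}$ for which every $m+\omega\cdot h$ lies in $[H]$.

Every nilsequence $\psi$ comes from a minimal nilsystem. If $W$ is a multiple of the number of its connected components, then the $W$-th power of the transformation is totally ergodic on each component. For such $W$, for $r$ of type (P), and for every $c$, (N3) gives
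\begin{equation}\label{E:local}
\lim_{N\to\infty}\E_{n\in[N]}\psi(r(Wn+c))=\lim_{N\to\infty}\E_{m\in[N]}\psi(Wm+r(c)).
\end{equation}
Hence, for admissible $r$ of either type and every uniform limit of nilsequences $\psi$,
\begin{equation}\label{E:nil}
\lim_{N\to\infty}\E_{n\in[N]}\psi(r(n))=\A\psi .
\end{equation}
For type (H), (N3) applied to periodic sequences shows that $d_W(c)=1/W$. So in this case $\A$ is the ordinary Ces\`aro limit.

The next result is known \cite{Leng,AH26}. We include the short argument of \cite{AH26}, adapted to linear iterates, in order to keep track of the step.

\begin{proposition}\label{P:dec}
The sequence $a$ of Theorem~\ref{T:1} has a decomposition satisfying (i) and (ii).
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the algebra of sums $\psi+e$, where $\psi$ is a uniform limit of $(\ell-1)$-step nilsequences and $e$ is null. As $\psi$ is uniformly recurrent, $\norm\psi_\infty\le\norm{\psi+e}_\infty$. Hence $\mathcal E$ is uniformly closed, and it suffices to show that $a\in\mathcal E$.

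We use induction on $\ell$, the case $\ell=1$ being trivial. Replacing $T_i$ by $T_iT_\ell^{-1}$, we may assume that $T_\ell=\id$. For $f\in L^2(\mu)$ put $a_f(n):=\int f\prod_{i<\ell}T_i^nf_i\,d\mu$, so that $\norm{a_f}_\infty\le\norm f_{L^2}$. For each $(\ell-1)$-step nilsequence $\psi$, the limit
$$
F_\psi:=\lim_{H\to\infty}\E_{h\in[H]}\psi(n+h)\prod_{i<\ell}T_i^{n+h}\bar f_i
$$
exists in $L^2(\mu)$, uniformly in $n\in\Z$, and is independent of $n$. This follows from (N1) and Walsh's theorem on a product system. So $a_{F_\psi}$ is the uniform limit of the sequences
$$
\E_{h\in[H]}\psi(n+h)\int\prod_{i<\ell}T_i^n(f_i\cdot T_i^h\bar f_i)\,d\mu ,
$$
which lie in $\mathcal E$ by induction. If $f$ is orthogonal to every $F_\psi$, then $a_f\bar\psi$ has mean zero for every $\psi$. Applying \cite[Theorem 1.1]{Fr15} to bounded approximations of $f$, we find that $|a_f|^2$ has mean zero. By Walsh's theorem this mean exists uniformly over intervals of $\Z$, so $a_f$ is null. Thus $a_f\in\mathcal E$ for all $f\in L^2(\mu)$.
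\end{proof}

By Proposition~\ref{P:dec} and \eqref{E:nil}, $\A a$ exists for every correlation sequence $a$. Taking $a(m)=\int g\,v(m)\,d\mu$ with $g\in L^\infty(\mu)$, we see that the weak limit $\A v$ in Theorem~\ref{T:2} exists.

\subsection{Proof of Theorem~\ref{T:2}}
Fix $r$. We prove the following statement by induction on $|J|$, for all $\ell$, all systems, and all $s\ge2$:
\begin{equation}\label{E:hyp}
\text{\eqref{E:main} holds if $f_i$ is $\cZ_{T_i^{\times s}}$-measurable for every $i\in[\ell]\setminus J$.}
\end{equation}
The case $J=[\ell]$ is the theorem. Note that a small change of one $f_i$ in $L^2(\mu)$ changes $v(m)$ by little in $L^2(\mu)$, uniformly in $m$.

If $J=\emptyset$, then by (N2) we may assume that $(v(m)(x))_m$ is a nilsequence for almost every $x$. Then \eqref{E:main} follows from \eqref{E:nil} and bounded convergence. From now on we fix $\ell$, $s$, and $J\ne\emptyset$, and assume the statement for all smaller values of $|J|$.

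\subsubsection{Two joinings}
Let $X_0$ be a compact metric space with $\ell$ commuting homeomorphisms, also denoted by $T_i$. Let $\gamma_k\colon X\to X_0$ be equivariant Borel maps, and let $N_k\to\infty$. \emph{For type (P) we allow only $X_0=X$ and $\gamma_k=\id$.} Put $\Omega:=X_0\times X^\ell$. By a \emph{tensor} we mean a function $z\otimes f_1\otimes\cdots\otimes f_\ell$ with $z$ continuous and the $f_i$ bounded and Borel. After passing to a subsequence, there are probability measures $\nu$ and $\lambda$ on $\Omega$ such that for all tensors
\begin{align*}
\int z\otimes f_1\otimes\cdots\otimes f_\ell\,d\nu&=\lim_{k\to\infty}\int z\circ\gamma_k\cdot\E_{n\in[N_k]}v(r(n))\,d\mu,\\
\int z\otimes f_1\otimes\cdots\otimes f_\ell\,d\lambda&=\lim_{k\to\infty}\int z\circ\gamma_k\cdot\A v\,d\mu .
\end{align*}
For continuous $f_i$ this is weak-$*$ compactness. The general case follows because all the measures involved have marginal $\mu$ on each of the last $\ell$ coordinates. We call $(\nu,\lambda)$ a \emph{pair} of the system. Both measures are invariant under the diagonal action of each $T_i$, which we again denote by $T_i$. For type (H), $\lambda$ is also invariant under
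$$
S:=\id\times T_1\times\cdots\times T_\ell .
$$

For given $f_1,\ldots,f_\ell$, \eqref{E:main} holds if and only if the two integrals above agree for all pairs and all $z$. Necessity is clear. For type (P), equality of the integrals identifies the weak limit, and Walsh's theorem gives mean convergence. For type (H), if \eqref{E:main} fails, there are $N_k\to\infty$ and Borel functions $|g_k|\le1$ such that $\int g_k\,(\E_{n\in[N_k]}v(r(n))-\A v)\,d\mu$ stays away from $0$. Let $X_0$ be the $\Z^\ell$-shift over the closed unit disc, let $\gamma_k(x):=(g_k(T_1^{m_1}\cdots T_\ell^{m_\ell}x))_{m\in\Z^\ell}$, and let $z$ be the coordinate at $0$. Then the two integrals differ.

Let $\cA$ be the $\sigma$-algebra on $\Omega$ generated by the coordinates $i\in J$. Let $\cN$ be generated by the coordinate $0$ and, for $i\in[\ell]\setminus J$, by the $\cZ_{T_i^{\times s}}$-measurable functions of the coordinate $i$. Both are invariant under $T_1,\ldots,T_\ell$. To prove \eqref{E:hyp} we have to show that $\nu=\lambda$ on $\cN\vee\cA$ for every pair.

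Below, $b$ denotes the function $\prod_{i\in J}f_i(x_i)$ on $\Omega$. Note that by (B3), $\cN\subset\cZ_{S^{\times s}}$ for every $S$-invariant measure whose last $\ell$ marginals equal $\mu$.

\begin{lemma}\label{L:four}
Let $(\nu,\lambda)$ be a pair, let $j\in J$, and let $F$ be bounded and $\cN$-measurable.
\begin{enumerate}[(i)]
\item $\nu=\lambda$ on $\cN$.
\item $\nu=\lambda$ on $\cA$.
\item If $f_j$ is $\cZ_{L(j,s+1)}$-measurable, then $\int Fb\,d\nu=\int Fb\,d\lambda$.
\item If $\nn{f_j}_{L(j,s)}=0$, then $\int Fb\,d\lambda=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the case $J=\emptyset$ of \eqref{E:hyp}. For (ii), write
$$
\int\prod_{i\in J}T_i^mf_i\,d\mu=\int f_j\prod_{i\in J\setminus\{j\}}(T_iT_j^{-1})^mf_i\,d\mu
$$
and apply the induction hypothesis to the $|J|-1$ transformations on the right.

In (iii) and (iv), by the monotone class theorem we may assume that $Fb$ is a tensor $z\otimes f_1\otimes\cdots\otimes f_\ell$ whose factors $f_i$, $i\notin J$, are as in \eqref{E:hyp}.

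For (iii) it suffices to prove \eqref{E:main} for these functions, and we may do so in the extension given by Lemma~\ref{L:ext}. There $f_j$ is an $L^2$-limit of finite sums of products $f_j'\prod_{i\in J\setminus\{j\}}w_i$ of bounded functions, where $f_j'$ is $\cZ_{T_j^{\times(s+1)}}$-measurable and $T_jw_i=T_iw_i$. Substituting such a product for $f_j$ in $v(m)$ amounts to replacing $f_j$ by $f_j'$ and $f_i$ by $f_iw_i$ for $i\in J\setminus\{j\}$. So \eqref{E:hyp} for $J\setminus\{j\}$ and $s+1$ applies.

For (iv), fix $W$ and consider on $X^{\ell+1}\times\Z/W\Z$ the measure
$$
\lim_{N\to\infty}\E_{m\in[N]}\,(\id,T_1^m,\ldots,T_\ell^m)_*\mu\times\delta_{m\bmod W}.
$$
Let $S$ add $1$ to the last coordinate, and let the $T_i$ fix it. The measure is invariant under these maps, and functions of the last coordinate are $\cZ_{S^{\times s}}$-measurable because $s\ge2$. By Lemma~\ref{L:lin}, $g\otimes f_1\otimes\cdots\otimes f_\ell\otimes\one_{\{c\}}$ has integral zero for all $g\in L^\infty(\mu)$ and all $c$. Hence $\A_Wv=0$ for every $W$, and so $\A v=0$.
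\end{proof}

\subsubsection{Degree lowering}
By a \emph{$J$-list} we mean a list with entries in $\{T_i\colon i\in J\}$. For a $J$-list $L$, let $\cN_L\subset\cN$ be the $\sigma$-algebra $\cZ_L$ of the system $(\Omega,\cN,\nu)$. By Lemma~\ref{L:four}(i), it makes no difference if we use $\lambda$ instead. The same holds for dual functions of $\cN$-measurable functions.

\begin{proposition}\label{P:lower}
For every $J$-list $L$, every system, and every pair, $\nu=\lambda$ on $\cN_L\vee\cA$.
\end{proposition}

\begin{proof}
For the empty list this is Lemma~\ref{L:four}(ii). Assume it for a list $L$ of length $t$ and for all systems. Let $j\in J$ and $T:=T_j$. We must show that $\int Fb\,d\nu=\int Fb\,d\lambda$ when $F$ is bounded and $\cN_{L,T}$-measurable. By Lemma~\ref{L:four}(iii) we may subtract $\E(f_j|\cZ_{L(j,s+1)})$ from $f_j$, and so assume that
\begin{equation}\label{E:unif}
\nn{f_j}_{L(j,s+1)}=0 .
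\end{equation}
Then $\int Fb\,d\lambda=0$ by Lemma~\ref{L:four}(iv). It remains to prove that $G:=\E_\nu(b|\cN)$ satisfies $\nn G_{L,T}=0$.

Put
$$
y_h:=\cD_L(G\cdot T^h\bar G),\qquad B_H:=\E_{h\in[H]}T^{-h}(b\,y_h).
$$
Each $y_h$ is $\cN_L$-measurable. Since $T^h\bar G\cdot y_h$ is $\cN$-measurable, \eqref{E:ind} gives
$$
\nn G_{L,T}^{2^{t+1}}=\lim_{H\to\infty}\E_{h\in[H]}\int b\cdot T^h\bar G\cdot y_h\,d\nu=\lim_{H\to\infty}\int\bar G\,B_H\,d\nu .
$$
So it is enough to show that $B_H\to0$ in $L^2(\nu)$.

For $\theta\in\{\mu,\nu,\lambda\}$ let $\theta^{(3)}$ be the threefold relative product of $\theta$ over $\cI(T)$, with all transformations acting diagonally. Thus
$$
\int g_0\otimes g_1\otimes g_2\,d\theta^{(3)}=\lim_{H\to\infty}\E_{h,h'\in[H]}\int g_0\cdot T^{-h}g_1\cdot T^{-h'}g_2\,d\theta .
$$
We expand $|B_H|^2$, write out the dual functions $T^{-h}y_h=\cD_L(\bar G\cdot T^{-h}G)$, and use the Fubini principle to average over $h,h'$ first. For $\theta\in\{\nu,\lambda\}$ this gives
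\begin{equation}\label{E:three}
\lim_{H\to\infty}\norm{B_H}_{L^2(\theta)}^2=\int Y\cdot(1\otimes b\otimes\bar b)\,d\theta^{(3)},
\end{equation}
where, with dual functions taken with respect to $\theta^{(3)}$,
$$
Y:=\cD_L(\bar G\otimes G\otimes1)\cdot\overline{\cD_L(\bar G\otimes1\otimes G)} .
$$
The function $Y$ is measurable with respect to both $\cN^{\otimes3}$ and $\cZ_L$. The function $1\otimes b\otimes\bar b$ is the product over $i\in J$ of $\tilde f_i:=1\otimes f_i\otimes\bar f_i$, evaluated at the three $i$-th coordinates. These coordinates have joint distribution $\mu^{(3)}$, and by the Fubini principle and \eqref{E:unif},
\begin{equation}\label{E:unif3}
\nn{\tilde f_j}_{L(j,s)}=\nn{f_j}_{L(j,s+1)}^2=0 .
\end{equation}

\emph{Type (H).} The function $B_H$ is $\cN_L\vee\cA$-measurable, so it has the same norm in $L^2(\nu)$ and in $L^2(\lambda)$. The measure $\lambda^{(3)}$ is invariant under the diagonal action of $S$, and $\cN^{\otimes3}\subset\cZ_{S^{\times s}}$. By \eqref{E:unif3} and Lemma~\ref{L:lin}, the right side of \eqref{E:three} vanishes for $\theta=\lambda$.

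\emph{Type (P).} Let $(\tilde\nu,\tilde\lambda)$ be the pair of the system $(X^3,\mu^{(3)})$, and let $\tilde\cN$, $\tilde\cA$ be the corresponding $\sigma$-algebras. Identify $\Omega^3$ with $(X^3)^{\ell+1}$. Since $r$ is a polynomial, the Fubini principle lets us exchange the average over $n$ with the average over $h,h'$. This shows that $\nu^{(3)}=\tilde\nu$. By (B3) we have $\cN^{\otimes3}\subset\tilde\cN$, so the integrand in \eqref{E:three} for $\theta=\nu$ is $\tilde\cN_L\vee\tilde\cA$-measurable. By our assumption on $L$, its integrals with respect to $\tilde\nu$ and $\tilde\lambda$ agree. The latter is zero by \eqref{E:unif3} and Lemma~\ref{L:four}(iv).
\end{proof}

\subsubsection{Seminorm control}
We first show that, along suitable progressions, an admissible sequence is locally given by polynomials with a fixed leading coefficient.

\begin{lemma}\label{L:taylor}
There are $u\colon\N\to\R$ with $r=\lfloor u\rfloor$, a permutation $\sigma$ of $\N$ with $\sigma(n)/n\to1$, an integer $d\ge1$, and functions $\alpha_1,\ldots,\alpha_d\colon\N\to\R$, where $\alpha_d$ is a constant $\beta\ne0$, such that:
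\begin{enumerate}[(i)]
\item the upper density of $\{n\colon\norm{u(n)}\le\delta\}$ tends to $0$ as $\delta\to0$;
\item for each $h\in\Z$, $u(\sigma^hn)-P_n(h)\to0$ in density, where $P_n(h):=u(n)+\sum_{e=1}^d\alpha_e(n)h^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
For type (P) take $u:=r+1/2$. For type (H) take the given $u$, which is equidistributed modulo $1$ by \cite{Bo94}. In both cases (i) holds.

Given $\kappa\colon\N\to\N$ with $\kappa(t)=o(t)$, split $\N$ into consecutive intervals $[t_i,t_i+\kappa(t_i)M_i)$, where $M_i:=\lceil(t_i/\kappa(t_i))^{1/2}\rceil$. Then $M_i\to\infty$ and $\kappa(t_i)M_i=o(t_i)$. Let $\sigma$ add $\kappa(t_i)$ cyclically on the $i$-th interval. For fixed $h$ and all $n$ outside a set of density zero, we have $\sigma^hn=n+h\kappa(t_i)$, where $i$ is the index of the interval containing $n$. For type (P) the choice $\kappa=1$ gives (ii).

For type (H), choose $d\ge1$ with $u^{(d)}(t)\to0$. Since $u$ lies in a Hardy field, $|u^{(d)}(t)|$ and $t^d|u^{(d)}(t)|$ are eventually monotone.

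Suppose that the second function is bounded. Integrating $d-1$ times gives $u'(t)=p'(t)+O(1/t)$ for some $p\in\R[t]$, and $p$ is non-constant because $|u(t)|/\log t\to\infty$. Then $u(n+h)=u(n)+p(n+h)-p(n)+o(1)$. So (ii) holds with $\kappa=1$ and with $\deg p$ in place of $d$.

Otherwise $t^d|u^{(d)}(t)|$ increases to infinity while $|u^{(d)}(t)|$ decreases to zero. Hence $u^{(d)}(t')/u^{(d)}(t)\to1$ when $t\to\infty$ and $t'/t\to1$. For large $t$ put $\kappa(t):=\lceil|u^{(d)}(t)|^{-1/d}\rceil$. Then $\kappa(t)=o(t)$, and $\kappa(t)^du^{(d)}(t)$ tends to $1$ or to $-1$. Taylor's formula with Lagrange remainder gives (ii), with $\alpha_e(n)=u^{(e)}(n)\kappa(t_i)^e/e!$ for $e<d$ and $\beta=\pm1/d!$.
\end{proof}

The point of the next result is that the transformations $T_i$ with $i\notin J$ do not appear in its hypothesis.

\begin{proposition}\label{P:control}
Let $(\nu,\lambda)$ be a pair, and let $F$ be a bounded $\cN$-measurable function with $\nn F_L=0$ for all non-empty $J$-lists $L$. Then $\int Fb\,d\nu=0$.
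\end{proposition}

\begin{proof}
We may assume that $F$ and the $f_i$ are bounded by $1$. We use the notation of Lemma~\ref{L:taylor} and put $t:=sd$.

\emph{Step 1: an auxiliary system.} Equip $[0,1)^\ell$ with Lebesgue measure. On $\hat X:=X\times[0,1)^\ell$ consider the commuting suspension flows
$$
\phi_i^\xi(x,\tau):=\big(T_i^{\lfloor\tau_i+\xi\rfloor}x,\,(\tau_1,\ldots,\{\tau_i+\xi\},\ldots,\tau_\ell)\big),\qquad\xi\in\R .
$$
The same formula defines flows on $\hat\Omega:=(\Omega,\nu)\times[0,1)^\ell$. All these flows are strongly continuous on $L^2$.

The uniformly bounded families $g=(g_{k,n})_{k,n\in\N}$ in $L^\infty(\hat X)$ form a commutative $C^*$-algebra, which we identify with $C(K)$ for a compact space $K$. Fix a non-principal ultrafilter $\mathcal U$ on $\N$ and define a probability measure $\theta$ on $K$ by
$$
\int g\,d\theta:=\lim_{k\to\mathcal U}\E_{n\in[N_k]}\int_{\hat X}g_{k,n}.
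$$
The formulas
$$
(\sigma g)_{k,n}:=g_{k,\sigma n},\qquad(\phi_i^\xi g)_{k,n}:=\phi_i^\xi g_{k,n},\qquad(U_{i,e}g)_{k,n}:=\phi_i^{\alpha_e(n)}g_{k,n}
$$
define $\theta$-preserving homeomorphisms of $K$. The $U_{i,e}$ commute with each other, and $U_{i,d}=\phi_i^\beta$. We do not need them to commute with $\sigma$. The space $K$ is not metrizable, but each use of a quoted result involves countably many functions and maps, and so takes place in a metrizable factor.

Consider the algebra of functions on $\hat\Omega$ spanned by products of a tensor with a bounded Borel function of $\tau$. It is invariant under the flows. For $\Phi$ in this algebra put
$$
(\iota\Phi)_{k,n}(x,\tau):=\Phi(\gamma_kx,T_1^{r(n)}x,\ldots,T_\ell^{r(n)}x,\tau).
$$
The map $\iota$ respects products and conjugation, commutes with the flows, and preserves integrals by the definition of $\nu$. It therefore extends to $L^\infty(\hat\Omega)$ and makes $\hat\Omega$ a factor of $(K,\theta)$. Fix $\delta\in(0,1)$ and let
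$$
\hat F:=\iota(F\otimes\one_{[0,\delta)^\ell}).
$$

\emph{Step 2: $\hat F$ is $\cZ_{\sigma^{\times t}}$-measurable.} The images under $\iota$ of functions of $\tau$ and of functions of the coordinate $0$ are $\sigma$-invariant. So it suffices to treat the families $(T_i^{r(n)}f)_{k,n}$, where $f$ is $\cZ_{T_i^{\times s}}$-measurable and $|f|\le1$. By (N2) and Lemma~\ref{L:taylor}(i), such a family is an $L^1(\theta)$-limit of families of the form
$$
w_{k,n}(x,\tau):=\Psi_x(u(n)),\qquad\Psi_x(\xi):=\eta(\{\xi\})\,f'(T_i^{\lfloor\xi\rfloor}x).
$$
Here $f'$ is as in (N2), and $\eta\colon[0,1]\to[0,1]$ is continuous and vanishes near $0$ and $1$. It is enough to show that $w$ is $\cZ_{\sigma^{\times t}}$-measurable.

For almost every $x$ we can write $f'(T_i^mx)=\Phi(g^m\Gamma)$ on an $(s-1)$-step nilmanifold $G/\Gamma$, with $G$ connected and simply connected \cite[Paragraph 1.11]{L05}. Then $\Psi_x(\xi)=\Phi'(g^\xi\Gamma,\xi+\Z)$, where
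$$
\Phi'(y,\xi+\Z):=\eta(\{\xi\})\,\Phi(g^{-\{\xi\}}y)
$$
is continuous on $G/\Gamma\times\R/\Z$. Filter $G\times\R$ by repeating each term of its lower central series $d$ times. This filtration has degree at most $(s-1)d<t$, and $h\mapsto(g^{P(h)},P(h))$ is adapted to it for every $P\in\R[h]$ of degree at most $d$. Given $\varepsilon>0$, (N4) provides $C(x)<\infty$ such that
\begin{equation}\label{E:anti}
|\E_{h\in[H]}c(h)\Psi_x(P(h))|\le\varepsilon+C(x)\norm c_{U^t[H]}^{2^t}
\end{equation}
for all such $P$, all $H$, and all $c$ bounded by $1$. It is enough to test \eqref{E:anti} on countably many $P$ and $c$, so the least valid $C(x)\geq 0$ is measurable in $x$. Choose $C$ such that $C(x)\le C$ outside a set of measure $\varepsilon$.

The functions $\Psi_x$ have a common modulus of continuity. By Lemma~\ref{L:taylor}(ii), $\sigma^hw$ therefore agrees $\theta$-almost everywhere with the family $(\Psi_x(P_n(h)))_{k,n}$. Let $q\in C(K)$ with $|q|\le1$. We use the invariance of $\theta$ under $\sigma$, and apply \eqref{E:anti} with $c(h)=q_{k,\sigma^hn}(x,\tau)$. This gives
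$$
\Big|\int q\,w\,d\theta\Big|=\Big|\int\E_{h\in[H]}\sigma^hq\cdot\sigma^hw\,d\theta\Big|\le2\varepsilon+C\int\norm{(\sigma^hq)_h}_{U^t[H]}^{2^t}\,d\theta .
$$
The last integral is an average of $\int\prod_\omega\cC^{|\omega|}\sigma^{m+\omega\cdot h}q\,d\theta$ over a F{\o}lner sequence in $\Z^{1+t}$, so it tends to $\nn q_{\sigma^{\times t}}^{2^t}$ as $H\to\infty$. The resulting inequality extends by approximation to all measurable $q$ with $|q|\le1$. Hence $\int q\,w\,d\theta=0$ whenever $\nn q_{\sigma^{\times t}}=0$, and the claim follows from (B2).

\emph{Step 3: $\nn{\hat F}_L=0$ for every non-empty list $L$ with entries in $\{\phi_i^\beta\colon i\in J\}$.} With $\phi_i^1=T_i\times\id$ in place of $\phi_i^\beta$, this follows from the hypothesis on $F$. By (B1) we may assume that the list has at least two entries, and we change them one at a time.

So suppose that $\nn{\hat F}_{L',\phi_i^1}=0$, where $L'$ is a non-empty list of maps taken from the flows. The function
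$$
\rho(\xi):=\nn{\hat F\cdot\cC\phi_i^\xi\hat F}_{L'}^{2^{|L'|}}
$$
is bounded and non-negative. It is uniformly continuous because $\hat F$ comes from $\hat\Omega$. By the Fubini principle and the inequality in (B1), $\E_{|h|\le H}\rho(h+\xi)\to0$ for every $\xi$. Integrating over $\xi\in[0,1]$ gives $\frac1H\int_{-H}^H\rho\to0$. By uniform continuity, $\E_{h\in[H]}\rho(\beta h)\to0$. By \eqref{E:ind}, this says that $\nn{\hat F}_{L',\phi_i^\beta}=0$.

\emph{Step 4: conclusion.} For $i\in J$ let $\hat b_i:=(\phi_i^{u(n)}(f_i\otimes1))_{k,n}$, and let $\hat b:=\prod_{i\in J}\hat b_i$. By Lemma~\ref{L:taylor}(ii) and strong continuity,
\begin{equation}\label{E:shift}
\sigma^h\hat b_i=U_{i,1}^{h}U_{i,2}^{h^2}\cdots U_{i,d}^{h^d}\,\hat b_i\qquad\theta\text{-almost everywhere, for all }h\in\Z .
\end{equation}
Let $\cY$ be the $\sigma$-algebra generated by the functions $\sigma^c\hat b_i$ with $c\in\Z$ and $i\in J$. Consider a dual function for $\sigma^{\times t}$ whose inputs are monomials in these functions and their conjugates. It is a limit of averages over $h\in[H]^t$ of a product of terms $\sigma^{c+\omega\cdot h}\hat b_i$ with $\omega\ne0$, or of their conjugates. By \eqref{E:shift}, these are polynomial averages for the action generated by the $U_{i,e}$. The part of top degree of each iterate has the form $U_{i,d}^{(\omega\cdot h)^d}$. By Step 3 and Theorem~\ref{T:PET}, the product of $\hat F$ with this dual function has integral zero.

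By linearity and approximation, the same holds for all dual functions with bounded $\cY$-measurable inputs. By (B2) and (B3), it holds for $\E(\hat b|\cZ_{\sigma^{\times t}})$. Step 2 now gives $\int\hat F\,\hat b\,d\theta=0$.

Finally, if $\tau\in[0,\delta)^\ell$ and $\norm{u(n)}>\delta$, then $\lfloor\tau_i+u(n)\rfloor=r(n)$ for all $i$. So $\hat b_{k,n}$ agrees with $(\iota(b\otimes1))_{k,n}$ at such points. Writing $\bar d$ for upper density, we obtain
$$
\delta^\ell\Big|\int Fb\,d\nu\Big|=\Big|\int\hat F\cdot\big(\iota(b\otimes1)-\hat b\big)\,d\theta\Big|\le2\delta^\ell\,\bar d\big(\{n\colon\norm{u(n)}\le\delta\}\big).
$$
Divide by $\delta^\ell$, let $\delta\to0$, and use Lemma~\ref{L:taylor}(i).
\end{proof}

\subsubsection{End of the induction}
Let $(\nu,\lambda)$ be a pair. We need $\int Fb\,d\nu=\int Fb\,d\lambda$ for all bounded $\cN$-measurable $F$. Pick $j\in J$. By Lemma~\ref{L:four}(iii) we may assume \eqref{E:unif}, and then the right side is always zero by Lemma~\ref{L:four}(iv). Let $G:=\E_\nu(b|\cN)$. Proposition~\ref{P:lower} gives $\E(G|\cN_L)=0$, and hence $\nn G_L=0$, for every non-empty $J$-list $L$. Proposition~\ref{P:control} applied to $\bar G$ gives
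$$
\int|G|^2\,d\nu=\int\bar G\,b\,d\nu=0 .
$$
So the left side is zero as well. This proves \eqref{E:hyp}, and with it Theorem~\ref{T:2}. \qed

\subsection{Proof of Theorem~\ref{T:1}}
Take the decomposition of Proposition~\ref{P:dec} and let $e:=|a_{er}|^2$. Products and conjugates of correlation sequences are correlation sequences. So by (N1), $e$ is a uniform limit of linear combinations of correlation sequences. Integrating \eqref{E:main} and passing to uniform limits, we get
\begin{equation}\label{E:e}
\lim_{N\to\infty}\E_{n\in[N]}e(r(n))=\A e=0,
\end{equation}
since $\A_We=0$ for every $W$ by (ii).

For the primes we use a comparison theorem of A.~Koutsogiannis and K.~Tsinas \cite[Theorem 1.1]{KT}; for type (P) see also \cite[Proposition 3.6]{FHK13}. Let $\Lambda$ be the von Mangoldt function, $\varphi$ Euler's function, and $W$ the product of the primes up to $w$. Their theorem gives, for admissible $r$ and every correlation sequence $a'$,
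$$
\lim_{w\to\infty}\limsup_{N\to\infty}\max_{\substack{c\in[W]\\(c,W)=1}}\Big|\E_{n\in[N]}\Big(\frac{\varphi(W)}W\Lambda(Wn+c)-1\Big)a'(r(Wn+c))\Big|=0 .
$$
The non-negative weights $\frac{\varphi(W)}W\Lambda(Wn+c)$ have mean $1$. So this statement passes to uniform limits of linear combinations, and in particular to $e$. Since $e\ge0$, \eqref{E:e} gives $\E_{n\in[N]}e(r(Wn+c))\to0$ for all $W$ and $c$. Averaging over $c$ and letting $w\to\infty$, we find that $\E_{n\in[N]}\Lambda(n)e(r(n))\to0$. By the prime number theorem, $\E_{n\in[N]}e(r(p_n))\to0$. \qed

\subsection{Proof of Theorems~\ref{T:3} and \ref{T:4}}
For type (H), Theorem~\ref{T:3} follows from Theorem~\ref{T:2} and the multiple recurrence theorem of H.~Furstenberg and Y.~Katznelson \cite{FuK78}.

Now let $r$ be an intersective polynomial, and put $a(n):=\mu(A\cap T_1^{-n}A\cap\cdots\cap T_\ell^{-n}A)$. By the uniform version of the same theorem \cite{BHMP00}, there is $\varepsilon>0$ such that $\lim_N\E_{m\in[N]}a(Wm)\ge3\varepsilon$ for all $W\in\N$. Choose a nilsequence $\psi$ with $\norm{a_{st}-\psi}_\infty\le\varepsilon$, then $W$ for which \eqref{E:local} holds, and then $c\in[W]$ with $W\mid r(c)$. By \eqref{E:local} and parts (ii) and (iii) of Theorem~\ref{T:1},
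$$
\lim_{N\to\infty}\E_{n\in[N]}a(r(Wn+c))\ge\lim_{N\to\infty}\E_{m\in[N]}a(Wm)-2\varepsilon\ge\varepsilon .
$$
As $a\ge0$, the limit in Theorem~\ref{T:3} is at least $\varepsilon/W$.

In Theorem~\ref{T:4}, (ii) implies (i) by (N1). Conversely, (i) implies that the averages of $a_{st}(r_n)$ converge. The averages of $|a_{er}(r_n)|^2$ tend to zero by Theorem~\ref{T:1}(iii), because $k_n=O(n)$. This gives (ii). \qed

\end{document}
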